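\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\om}{\omega}
\newcommand{\prf}{\noindent {\bfseries Proof} \ }
\newcommand{\qed}{\mbox{ $\square$}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\begin{center}
{\Large {\bfseries Vertex operator algebras generated by\\ rational subalgebras}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

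\begin{abstract}
A unitary vertex operator algebra generated by strongly rational unitary
subalgebras with positive conformal weights is proved to be strongly rational.
An inequality for its characters is also obtained, which bounds the dimension
of each homogeneous subspace in terms of the generators alone. In particular,
any $n$ Ising vectors in a unitary vertex operator algebra generate a strongly
rational subalgebra whose weight $k$ subspace has dimension at most
$(3n)^{16k}$. When the weight one subspace is zero, the order of the group
generated by their Miyamoto involutions is bounded by a function of $n$.
\end{abstract}

\section{Introduction}

Many vertex operator algebras arise inside a larger one as fixed points, as
commutants, or as the subalgebra generated by several known subalgebras. All
three constructions occur in the work of Dong, Lam, Tanabe, Yamada, and
Yokoyama \cite{DLTYY} on the $W_3$ algebra $\W$ of central charge $6/5$. There
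$\W$ is the $\Z_3$-orbifold of a commutant $M$ in $V_{\sqrt{2}A_2}$, and $M$ is
generated by two Ising vectors, that is, by two copies of $L(1/2,0)$. Finite
orbifolds are now known to preserve strong rationality \cite{CM, Mc, R}. This
paper is concerned with the third construction. We ask whether an algebra
generated by rational subalgebras is rational, and how large it can be.

Both questions have been studied for Ising vectors, which define involutions of
the ambient algebra \cite{M1} and in particular the $2A$ elements of the
Monster. Sakuma \cite{S} proved that the Griess algebra generated by two Ising
vectors has dimension at most $8$ and that the product of their involutions has
order at most $6$. The corresponding vertex operator algebras were constructed
in \cite{LYY}. Any number of generators can be handled if all of them are of
$\sigma$-type \cite{JLY, Ma}. Beyond such special configurations, finiteness is
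a basic problem of Ivanov's Majorana theory \cite{I}. As far as we know,
neither rationality nor a bound on the dimension was available for three
arbitrary Ising vectors.

We prove that a unitary vertex operator algebra generated by $C_2$-cofinite
unitary subalgebras is $C_2$-cofinite (Theorem \ref{thm:c2}). If these
subalgebras are strongly rational with positive conformal weights, then so is
the algebra which they generate (Theorem \ref{thm:join}). Nothing is assumed
about their relative position. The closest earlier result is a criterion of
Dong, Jiao, and Xu \cite{DJX2}, which applies when the Virasoro element is
expressed as a linear combination of the Virasoro elements of regular unitary
subalgebras. We do not need such an expression. Already in the $3A$-algebra of
\cite{LYY}, the Virasoro element is not in the span of the Ising vectors.

We next estimate the size of the algebra. For a strongly rational $V$ with
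positive conformal weights and $0<q<1$, let
$\Theta_V(q)=\sum_M d_M \tr_M q^{L(0)}$, where $M$ runs over the irreducible
modules and $d_M$ is the quantum dimension. If $V$ is generated by subalgebras
$U^1,\ldots,U^n$ of the same kind, then (Theorem \ref{thm:sub})
\begin{equation*}
1-\frac{1}{\Theta_V(q)} \le \sum_{i=1}^n \Big(1-\frac{1}{\Theta_{U^i}(q)}\Big).
\end{equation*}
Hence $\dim V_k$ is bounded in terms of $k$ and the isomorphism classes of the
$U^i$. The bound involves neither the embeddings nor the central charge of $V$.

For $n$ Ising vectors we obtain $\dim V_k \le (3n)^{16k}$. If $V_1=0$, the
number of Ising vectors in the algebra which they generate is also bounded by a
polynomial in $n$, and the group generated by their involutions has bounded
order (Theorem \ref{thm:group}). This extends the finiteness in Sakuma's
theorem to any number of generators. It may be viewed as a solution of the
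restricted Burnside problem for these algebras and groups. We do not obtain a
bound on the central charge in general (see Remark \ref{rmk:c}).

The paper consists of the following parts. Section 2 collects known results.
In Section 3 we deduce $C_2$-cofiniteness from the invariant hermitian form,
which is also a main tool in \cite{DJX2, DLTYY}. In Section 4 we establish
rationality. As in \cite{Mc}, we use modular invariance to show that the
adjoint module is projective, but here this is done by an asymptotic estimate.
Section 5 contains the inequality for $\Theta_V$, and Section 6 its application
to Ising vectors.

\section{Subalgebras, modules, and trace functions}

Every vertex operator algebra $(V,Y,\1,\om)$ below satisfies
$V=\oplus_{k \ge 0}V_k$ and $V_0=\C\1$. Its central charge is denoted by $c$.
We write $Y(a,z)=\sum a_n z^{-n-1}$. For homogeneous $a$, set
$a(m)=a_{m+\wt a-1}$. This operator lowers weights by $m$. We extend
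$o(a)=a(0)$ linearly. Recall that
\begin{align}
[a_m,b_n] &= \sum_{j \ge 0}\binom{m}{j}(a_jb)_{m+n-j}, \label{comm}\\
(a_mb)_n &= \sum_{j \ge 0}(-1)^j\binom{m}{j}
\big(a_{m-j}b_{n+j}-(-1)^m b_{m+n-j}a_j\big). \label{assoc}
\end{align}

We say that $V$ is \emph{strongly rational} if it is simple, self-dual,
rational, and $C_2$-cofinite. Every weak module is then a direct sum of
irreducible ordinary modules \cite{ABD}. A strongly rational $V$ is called
\emph{positive} if each irreducible module other than $V$ has positive lowest
weight.

\subsection{Subalgebras}

A \emph{subalgebra} of $V$ will mean a vertex subalgebra $U$ with its own
Virasoro element $\om^U$, of central charge $c_U$, such that
$L^U(n)=(\om^U)_{n+1}$ agrees with $L(n)$ on $U$ for $n \ge -1$ (cf.
\cite{FZ}). By \eqref{comm}, $L(0)-L^U(0)$ commutes with the action of $U$ on
any weak $V$-module $W$. Set
\begin{equation*}
\Omega_U(W)=\{w \in W \,|\, L^U(0)w=0\}.
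\end{equation*}
Generation always refers to generation as a vertex algebra.

\begin{lem}\label{lem:vac}
Suppose $V$ is generated by positive strongly rational subalgebras $U^i$,
$i \in I$, and let $W$ be a weak $V$-module.

$(1)$ Each $L^{U^i}(0)$ is semisimple on $W$ with nonnegative eigenvalues.

$(2)$ If $w \in \Omega_{U^i}(W)$ for all $i$, then $a \mapsto a_{-1}w$ is a
homomorphism of $V$-modules from $V$ to $W$.
\end{lem}

\prf The module $W$ is a direct sum of irreducible $U^i$-modules, which gives
(1). By positivity, $\Omega_{U^i}(W)$ is spanned by the vacuum vectors of the
summands isomorphic to $U^i$. Thus in (2) the space
$\{a \in V \,|\, a_nw=0 \text{ for } n \ge 0\}$ contains every $U^i$. It is a
vertex subalgebra by \eqref{assoc}, and so it equals $V$. Hence $w$ is a
vacuum-like vector, and (2) follows from \cite{Li1}. \quad\qed

\subsection{Modules for a $C_2$-cofinite algebra}

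For a module $W$ and $n \ge 2$, let $C_n(W)$ be the span of the vectors
$a_{-n}w$. It contains $a_{-m}w$ for all $m \ge n$. Assume in this subsection
that $V$ is $C_2$-cofinite. Let $\CC$ be the category of $V$-modules
$W=\oplus_\lambda W_\lambda$ whose generalized $L(0)$-eigenspaces $W_\lambda$
are finite dimensional and whose weights are bounded below. We use the
following results.

\medskip
(A) There are finitely many irreducible modules. Their lowest weights and $c$
are rational numbers, and $\ch W(q)=\sum_\lambda (\dim W_\lambda) q^\lambda$
converges for $W \in \CC$ and $0<q<1$. Every finitely generated admissible
module lies in $\CC$ \cite{B, M2, Z}.

\medskip
(B) If $W$ is irreducible, then $\dim W/C_n(W)<\infty$ for all $n \ge 2$
\cite{B}.

\medskip
(C) $\CC$ is a finite abelian category. It is a braided monoidal category with
unit $V$, and its tensor product $\boxtimes$ is right exact \cite{H2}.

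\begin{lem}\label{lem:growth}
For each $W \in \CC$ there is a constant $K$ such that
$\ch W(q) \le K \ch V(q)$ for $e^{-2\pi} \le q<1$.
\end{lem}

\prf Since $W$ has finite length, we may assume it to be irreducible. Following
Li \cite{Li2}, let $E_p(W)$ be the span of the vectors
$a^1_{-1-k_1}\cdots a^r_{-1-k_r}w$ with $k_j \ge 0$ and $\sum k_j \ge p$. This
filtration is compatible with weights and is finite on each weight space. By
\cite{Li2}, the operation $a_{-1}w$ makes $\gr V$ a commutative associative
algebra and $\gr W$ a module for it. Since
$a_{-1-k}=(L(-1)^ka)_{-1}/k!$, the module $\gr W$ is generated by
$E_0(W)/E_1(W)=W/C_2(W)$. This space has a finite homogeneous basis by (B), say
of weights $\lambda_1,\ldots,\lambda_s$. Hence
$\ch W(q) \le (q^{\lambda_1}+\cdots+q^{\lambda_s})\ch V(q)$. \quad\qed

\subsection{Trace functions}

For an irreducible module $M$ and $\tau$ in the upper half plane, set
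\begin{equation*}
Z_M(a,\tau)=\tr_M o(a)e^{2\pi i\tau(L(0)-c/24)}, \qquad
\chi_M(\tau)=Z_M(\1,\tau).
\end{equation*}
Let $V_{[k]}$ be the eigenspace with eigenvalue $k$ for Zhu's operator
\begin{equation*}
L[0]=L(0)+\sum_{n \ge 1}\frac{(-1)^{n-1}}{n(n+1)}L(n).
\end{equation*}
For a subalgebra $U$ we have $U_{[k]}=U \cap V_{[k]}$ and
$\om^U-(c_U/24)\1 \in U_{[2]}$.

\medskip
(D) Let $V$ be positive and strongly rational. There is a symmetric unitary
matrix $S=S^V$, indexed by the irreducible modules, such that
\begin{equation}\label{zhu}
Z_M(a,-1/\tau)=\tau^k\sum_N S_{MN}Z_N(a,\tau), \qquad a \in V_{[k]}.
\end{equation}
Write $0$ for the index of the module $V$, and set $d_M=S_{0M}/S_{00}$. Then
\begin{equation}\label{pf}
S_{0N}>0, \qquad |S_{MN}| \le d_M S_{0N}
\end{equation}
\cite{DJX1, DLN, H1, Z}. The second inequality holds because the numbers
$S_{MN}/S_{0N}$ are the eigenvalues of the fusion matrix of $M$ and $d_M$ is
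its Perron--Frobenius eigenvalue.

\medskip
When $V$ is only $C_2$-cofinite, \eqref{zhu} is replaced by Miyamoto's theorem
on pseudo-traces \cite{M2}. We use the formulation by Gui and Zhang \cite{GZ}.
Let $P$ be a projective generator of $\CC$ and $B=\End_V(P)$. The algebra $B$
is finite dimensional, and the nilpotent part $\nu$ of $L(0)$ lies in its
center. A symmetric linear function $\phi$ on $B$ defines a trace
$t_\phi(T|Q)$ for each endomorphism $T$ of a finitely generated projective
$B$-module $Q$, namely, the value of $\phi$ at the Hattori--Stallings trace
of $T$.

\medskip
(E) Each $P_\lambda$ is a projective $B$-module. For every irreducible module
$M$ there is a symmetric linear function $\phi$ on $B$ such that
\begin{equation}\label{pseudo}
Z_M(a,-1/\tau)=\tau^k\sum_\lambda
t_\phi\big(o(a)e^{2\pi i\tau(L(0)-c/24)}\,\big|\,P_\lambda\big),
\qquad a \in V_{[k]}.
\end{equation}

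The trace $t_\phi$ is additive on direct sums, and
$t_\phi(R \otimes T|E \otimes Q)=(\tr R)\,t_\phi(T|Q)$ for an endomorphism $R$
of a finite dimensional vector space $E$. Any $Q$ as above is a direct sum of
at most $\dim Q$ indecomposable projective modules, and these fall into
finitely many isomorphism classes. Since $\nu$ is central and nilpotent, there
are constants $K$ and $A$, independent of $Q$ and $\tau$, such that
\begin{equation}\label{tbound}
|t_\phi(e^{2\pi i\tau\nu}\,|\,Q)| \le K(1+|\tau|)^A\dim Q.
\end{equation}

\section{An invariant hermitian form and $C_2$-cofiniteness}

In this section $V$ is unitary \cite{CKLW, DL}. Thus $V$ has an antilinear
involutive automorphism $\theta$ and a positive definite hermitian form
$(\,\cdot\,,\,\cdot\,)$ with $(\1,\1)=1$ such that the adjoint of $a(m)$ is
\begin{equation}\label{adj}
a(m)^\dagger=(-1)^{\wt a}\sum_{j \ge 0}\frac{1}{j!}\big(L(1)^j\theta a\big)(-m).
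\end{equation}
Such a $V$ is simple and self-dual. A subalgebra $U$ is \emph{unitary} if
$\theta U=U$ and $\theta\om^U=\om^U$. By \cite[Section 5.4]{CKLW}, any vertex
subalgebra invariant under $\theta$ and $L(1)$ is a unitary subalgebra, whose
Virasoro element is the orthogonal projection of $\om$. In particular, any
family of unitary subalgebras generates a unitary subalgebra.

For $k \ge 0$, consider the graded subspace
\begin{equation*}
F_k=\{v \in V \,|\, a(m)v=0 \text{ for all homogeneous } a \in V
\text{ and } m>\wt a+k\}.
\end{equation*}

\begin{lem}\label{lem:F}
$(1)$ $C_2(V)^\perp \subset F_0$.

$(2)$ $b(n)F_k \subset F_{k+\wt b+|n|}$ for homogeneous $b \in V$ and
$n \in \Z$.
\end{lem}

\prf Let $m>\wt a$. By \eqref{adj}, $a(m)^\dagger$ is a sum of operators
$b_{\wt b-m-1}$ with $\wt b \le \wt a$. Their images lie in $C_2(V)$. Hence
$a(m)$ annihilates $C_2(V)^\perp$, and (1) holds.

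Now let $v \in F_k$ and $m>\wt a+k+\wt b+|n|$. Then $a(m)v=0$. By
\eqref{comm}, $[a(m),b(n)]$ is a linear combination of the operators
$(a_jb)(m+n)$ with $j \ge 0$. They annihilate $v$, because
$m+n>\wt (a_jb)+k$. Thus $a(m)b(n)v=0$. \quad\qed

\bigskip
We call a homogeneous vector $a$ \emph{tame} if, for all $n$ and $k$, the
restriction of $a_n$ to $F_k$ is bounded with respect to the norm of the
hermitian form. The tame vectors of a given weight form a vector space.

\begin{lem}\label{lem:closed}
If $a$ and $b$ are tame, then so is $a_mb$ for every $m \in \Z$.
\end{lem}

\prf Fix $n$ and $k$. The operators $b_{n+j}$ and $a_j$ vanish on the whole of
$F_k$ when $j$ is sufficiently large. Hence on $F_k$ the right hand side of
\eqref{assoc} is a fixed finite sum. By Lemma \ref{lem:F} (2), each of its
terms is a composite of bounded maps $F_k \to F_l \to V$ for some $l$.
\quad\qed

\begin{lem}\label{lem:tame}
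Every homogeneous vector in a $C_2$-cofinite unitary subalgebra $U$ is tame.
\end{lem}

\prf The operator $L(0)-L^U(0)$ is self-adjoint on each weight space of $V$ and
commutes with $U$. Its eigenspaces are ordinary $U$-modules. By \eqref{adj},
the orthogonal complement of a $U$-submodule is a $U$-submodule. Hence $V$ is
an orthogonal direct sum of irreducible $U$-modules $X_\alpha$. Let
\begin{equation*}
E_\alpha=\{x \in X_\alpha \,|\, u(m)x=0 \text{ for all homogeneous } u \in U
\text{ and } m>\wt u+k\}.
\end{equation*}
Then $F_k \subset \oplus_\alpha E_\alpha$. Since $u_{-k-2}=u(-\wt u-k-1)$, it
follows from \eqref{adj} that $E_\alpha$ is orthogonal to $C_{k+2}(X_\alpha)$.
Thus $E_\alpha$ is finite dimensional by (B).

An invariant hermitian form on an irreducible module is unique up to a scalar.
So for fixed $u \in U$ and $n$, the norm of $u_n : E_\alpha \to X_\alpha$
depends only on the isomorphism class of $X_\alpha$. There are finitely many
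classes by (A). As the $X_\alpha$ are mutually orthogonal, $u_n$ is bounded on
$\oplus_\alpha E_\alpha$. \quad\qed

\begin{thm}\label{thm:c2}
Let $V$ be a unitary vertex operator algebra. If $\om$ lies in the vertex
subalgebra generated by a family of $C_2$-cofinite unitary subalgebras, then
$V$ is $C_2$-cofinite.
\end{thm}

\prf By Lemmas \ref{lem:closed} and \ref{lem:tame}, $\om$ is tame. Thus $L(0)$
is bounded on the graded subspace $F_0$, and so $F_0$ is finite dimensional.
Since $C_2(V)$ is graded, Lemma \ref{lem:F} (1) gives
$\dim V/C_2(V) \le \dim F_0$. \quad\qed

\section{Rationality}

The hermitian form is not needed for the next step. Until Theorem
\ref{thm:join}, we assume that $V$ is simple, self-dual, and $C_2$-cofinite,
and that it is generated by positive strongly rational subalgebras $U^i$,
$i \in I$.

\subsection{Lowest weights}

\begin{prop}\label{prop:pos}
Every irreducible $V$-module other than $V$ has positive lowest weight.
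\end{prop}

\prf Let $\lambda_0$ be the minimum of the lowest weights of the irreducible
modules, and let $M$ be any irreducible module of lowest weight $\lambda_0$. It
is enough to show that $M \cong V$. Let $U \ne \C\1$ be one of the $U^i$. We
shall prove that $L^U(0)$ vanishes on the top level $M_{\lambda_0}$. In what
follows $0<t \le 1$, and the implied constants are independent of $t$.

First apply (E) to the module $V$ with $a=\1$ and $\tau=i/t$. All weights of
$P$ are at least $\lambda_0$. Hence \eqref{tbound} gives
\begin{equation}\label{est1}
\chi_V(it)=O\big(t^{-A}e^{2\pi(c/24-\lambda_0)/t}\big).
\end{equation}

Next, let $\phi$ be the function attached to $M$ in (E). Decompose
$P=\oplus_X X \otimes P^X$, where $X$ runs over the irreducible $U$-modules and
$P^X=\Hom_U(X,P)$. Both $B$ and $L(0)-L^U(0)$ act on $P^X$, and the nilpotent
part of the latter is $\nu$. Each generalized eigenspace $P^X_\mu$ for
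$L(0)-L^U(0)$ is isomorphic to a direct summand of some $P_\lambda$ as a
$B$-module. So it is projective, and we can set
\begin{equation*}
\psi_X(t)=\sum_\mu t_\phi(e^{-2\pi t\nu}\,|\,P^X_\mu)\,
e^{-2\pi t(\mu-(c-c_U)/24)}.
\end{equation*}
By \eqref{tbound} and Lemma \ref{lem:growth}, this series converges absolutely
and
\begin{equation}\label{est2}
\sum_X \chi_X(it)|\psi_X(t)|=O\big(\ch P(e^{-2\pi t})\big)=O\big(\chi_V(it)\big).
\end{equation}

For $u \in U_{[k]}$, we use \eqref{pseudo} with $\tau=it$ and then \eqref{zhu}
for $U$ with $\tau=i/t$. Since $(it)^k(i/t)^k=(-1)^k$, we obtain
\begin{equation*}
Z_M(u,i/t)=(it)^k\sum_X Z_X(u,it)\psi_X(t)
=(-1)^k\sum_{X,Y}S^U_{XY}Z_Y(u,i/t)\psi_X(t).
\end{equation*}
As $\om^U \in U_{[0]}+U_{[2]}$, this implies
\begin{equation}\label{est3}
Z_M(\om^U,i/t)=\sum_{X,Y}S^U_{XY}Z_Y(\om^U,i/t)\psi_X(t).
\end{equation}

Let $\kappa>0$ be the least nonzero weight which occurs in an irreducible
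$U$-module. The vectors of weight $0$ do not contribute to $Z_Y(\om^U,i/t)$.
So this function is $O(e^{2\pi(c_U/24-\kappa)/t})$. On the other hand,
\eqref{zhu} and the positivity of $U$ show that $\chi_X(it)$ is asymptotic to
$S^U_{X0}e^{2\pi c_U/24t}$ as $t \to 0$, and $S^U_{X0}>0$. Therefore
\begin{equation*}
Z_Y(\om^U,i/t)=O\big(e^{-2\pi\kappa/t}\chi_X(it)\big)
\end{equation*}
for all $X$ and $Y$. Combining this with \eqref{est1}, \eqref{est2}, and
\eqref{est3}, we have
\begin{equation*}
Z_M(\om^U,i/t)=O\big(t^{-A}e^{-2\pi\kappa/t}e^{2\pi(c/24-\lambda_0)/t}\big).
\end{equation*}
By Lemma \ref{lem:vac} (1), however,
\begin{equation*}
Z_M(\om^U,i/t) \ge \big(\tr_{M_{\lambda_0}}L^U(0)\big)e^{2\pi(c/24-\lambda_0)/t}
\ge 0.
\end{equation*}
Letting $t \to 0$, we see that $L^U(0)$ has trace $0$ on $M_{\lambda_0}$. Being
semisimple with nonnegative eigenvalues, it vanishes there.

This holds for every $U^i$. Lemma \ref{lem:vac} (2) now yields a nonzero
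homomorphism $V \to M$, which is an isomorphism. \quad\qed

\subsection{Complete reducibility}

\begin{prop}\label{prop:proj}
$V$ is a projective object of $\CC$.
\end{prop}

\prf Let $W \in \CC$. By Proposition \ref{prop:pos}, the weight $0$ subspace of
a composition factor of $W$ is either zero or the line $\C\1$ in a copy of $V$.
Hence $L^{U^i}(0)$ is nilpotent on $W_0$. It is also semisimple, so that
$W_0 \subset \Omega_{U^i}(W)$ for all $i$. By Lemma \ref{lem:vac} (2), the map
$f \mapsto f(\1)$ is an isomorphism from $\Hom_V(V,W)$ onto $W_0$. The functor
$W \mapsto W_0$ is exact. \quad\qed

\bigskip
We need a theorem of Etingof and Penneys \cite{EP}. Consider a Cauchy complete
$\C$-linear braided monoidal category with finite dimensional morphism spaces,
whose unit has endomorphism algebra $\C$. Let $M$ be an indecomposable object
such that the unit is a direct summand of $N \otimes M$ for some $N$. If
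$\dim\End(M^{\otimes r})<r!$ for some $r$, then $M$ has a dual object.

\begin{thm}\label{thm:rat}
A simple, self-dual, $C_2$-cofinite vertex operator algebra which is generated
by positive strongly rational subalgebras is strongly rational and positive.
\end{thm}

\prf Let $M$ be an irreducible module and $M'$ its contragredient. Since
$V' \cong V$, the symmetry of intertwining operators \cite{FHL} gives a nonzero
map $M' \boxtimes M \to V$. It is surjective, and it splits by Proposition
\ref{prop:proj}. Let $K$ be the largest length of a tensor product of two
irreducible modules. By right exactness, $M^{\boxtimes r}$ has length at most
$K^{r-1}$. Thus $\dim\End(M^{\boxtimes r}) \le K^{2r-2}<r!$ for large $r$, and
$M$ has a dual object $M^*$.

The functor $\Hom_V(M,-) \cong \Hom_V(V,M^* \boxtimes -)$ is right exact by (C)
and Proposition \ref{prop:proj}. Hence every irreducible module is projective,
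and $\CC$ is semisimple. By (A), an admissible module is a sum of submodules
belonging to $\CC$. So $V$ is rational. It is positive by Proposition
\ref{prop:pos}. \quad\qed

\bigskip
Theorems \ref{thm:c2} and \ref{thm:rat} give our first main result.

\begin{thm}\label{thm:join}
In a unitary vertex operator algebra, any family of positive strongly rational
unitary subalgebras generates a positive strongly rational unitary subalgebra.
In particular, there is a largest subalgebra with these properties.
\end{thm}

\begin{rmk}
According to the preprint \cite{O}, all irreducible modules for a unitary
strongly rational vertex operator algebra are unitarizable. This makes
positivity automatic in Theorem \ref{thm:join}. We do not use that result.
\end{rmk}

\section{An inequality for characters}

Throughout this section $V$ is positive and strongly rational, but not
necessarily unitary. For $0<q<1$, set
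\begin{equation*}
\Theta_V(q)=\sum_M d_M \ch M(q),
\end{equation*}
where $M$ runs over the irreducible $V$-modules. This series has nonnegative
coefficients, nonnegative exponents, and constant term $1$.

We first show that the vectors annihilated by $L^U(0)$ account for a definite
part of $\Theta_V$, which depends only on $U$. The transformation law of
branching functions in the proof is derived in the manner of Kac and Wakimoto
\cite{KW}. It requires no information about the commutant of $U$.

\begin{lem}\label{lem:frac}
If $U$ is a positive strongly rational subalgebra of $V$, then
\begin{equation*}
\sum_M d_M \tr_{\Omega_U(M)}q^{L(0)} \ge \frac{\Theta_V(q)}{\Theta_U(q)},
\qquad 0<q<1.
\end{equation*}
\end{lem}

\prf For an irreducible $V$-module $M$ and an irreducible $U$-module $X$, set
\begin{equation*}
b_{M,X}(\tau)=\tr_{\Hom_U(X,M)}e^{2\pi i\tau(L(0)-L^U(0)-(c-c_U)/24)}.
\end{equation*}
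These functions are holomorphic because $\chi_M$ converges absolutely. For
$u \in U$ we have $Z_M(u,\tau)=\sum_X Z_X(u,\tau)b_{M,X}(\tau)$. Apply
\eqref{zhu} to both $V$ and $U$. Then
\begin{equation*}
\sum_Y Z_Y(u,\tau)\Big(\sum_X S^U_{XY}b_{M,X}(-1/\tau)
-\sum_N S^V_{MN}b_{N,Y}(\tau)\Big)=0
\end{equation*}
for $u \in U_{[k]}$, and hence for all $u \in U$. The Zhu algebra of $U$ is
semisimple. So there are $u^X \in U$ such that $o(u^X)$ acts as $\delta_{XY}$
on the top level of $Y$. The matrix $(Z_Y(u^X,\tau))$ is invertible when the
imaginary part of $\tau$ is large. Thus the expressions in parentheses vanish
identically. Since $S^U$ is unitary,
\begin{equation}\label{branch}
b_{M,X}(-1/\tau)=\sum_{N,Y}S^V_{MN}\overline{S^U_{XY}}\,b_{N,Y}(\tau).
\end{equation}

Write $q=e^{-2\pi t}$ and $\beta_X=\sum_M d_M b_{M,X}(it)$. As $S^V$ is unitary
with real row $S^V_{0M}$, we have $\sum_M d_M S^V_{MN}=\delta_{N0}/S^V_{00}$.
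Hence \eqref{branch} gives
\begin{equation*}
\beta_X=\frac{1}{S^V_{00}}\sum_Y \overline{S^U_{XY}}\,b_{V,Y}(i/t).
\end{equation*}
All $b_{V,Y}(i/t)$ are nonnegative. So $\beta_X \le d_X\beta_0$ by \eqref{pf},
and
\begin{equation*}
q^{-c/24}\Theta_V(q)=\sum_X \chi_X(it)\beta_X \le q^{-c_U/24}\Theta_U(q)\beta_0.
\end{equation*}
Finally, $\Hom_U(U,M) \cong \Omega_U(M)$. Thus $q^{(c-c_U)/24}\beta_0$ is the
left hand side of the assertion. \quad\qed

\begin{thm}\label{thm:sub}
If $V$ is generated by positive strongly rational subalgebras
$U^1,\ldots,U^n$, then for $0<q<1$,
\begin{equation}\label{sub}
1-\frac{1}{\Theta_V(q)} \le \sum_{i=1}^n \Big(1-\frac{1}{\Theta_{U^i}(q)}\Big).
\end{equation}
\end{thm}

\prf For an irreducible module $M$, consider the weight preserving map
\begin{equation*}
M \longrightarrow \bigoplus_{i=1}^n M/\Omega_{U^i}(M).
\end{equation*}
By Lemma \ref{lem:vac} (2), its kernel is $\C\1$ if $M=V$ and $0$ otherwise. We
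compare graded dimensions, multiply by $d_M$, and sum over $M$. Using Lemma
\ref{lem:frac}, we get
\begin{align*}
\Theta_V(q)-1 &\le \sum_{i=1}^n \Big(\Theta_V(q)
-\sum_M d_M \tr_{\Omega_{U^i}(M)}q^{L(0)}\Big)\\
&\le \Theta_V(q)\sum_{i=1}^n \Big(1-\frac{1}{\Theta_{U^i}(q)}\Big).
\end{align*}
Now divide by $\Theta_V(q)$. \quad\qed

\bigskip
With equality, \eqref{sub} would be the classical formula for the Hilbert
series of a free product of connected graded associative algebras.

\begin{cor}\label{cor:bounds}
Let $V$ and $U^1,\ldots,U^n$ be as in Theorem \ref{thm:sub}.

$(1)$ Let $h$ be the least positive exponent occurring in the series
$\Theta_{U^i}$. Then every irreducible $V$-module other than $V$ has lowest
weight at least $h$.

$(2)$ Take $q$ so small that $\sum_i(\Theta_{U^i}(q)-1) \le 1/2$. Then
\begin{equation*}
\dim V_k \le q^{-k} \quad (k \ge 0), \qquad \sum_M d_M^2 \le 4q^{-c/12}.
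\end{equation*}
\end{cor}

\prf The right hand side of \eqref{sub} is at most
$\sum_i(\Theta_{U^i}(q)-1)$. Hence $\Theta_V(q)-1=O(q^h)$ as $q \to 0$, which
proves (1). In (2) we get $\Theta_V(q) \le 2$, and so
$\sum_{k \ge 1}(\dim V_k)q^k \le 1$. Writing $q=e^{-2\pi t}$, we also have
\begin{equation*}
\chi_V(i/t)=S_{00}\,q^{-c/24}\Theta_V(q) \le 2S_{00}\,q^{-c/24}
\end{equation*}
by \eqref{zhu}. Now $\chi_V(is) \ge e^{2\pi sc/24}$ for $s>0$, and $\chi_V(is)$
is asymptotic to $S_{00}e^{2\pi c/24s}$ as $s \to 0$. Thus $c \ge 0$ and
$\chi_V(i/t) \ge 1$. Since $\sum_M d_M^2=S_{00}^{-2}$, the last inequality of
(2) follows. \quad\qed

\section{Subalgebras generated by Ising vectors}

Let $V$ be a unitary vertex operator algebra. By an \emph{Ising vector} we mean
the Virasoro element of a unitary subalgebra isomorphic to $L(1/2,0)$. If
$V_1=0$, these are exactly the conformal vectors of central charge $1/2$ in the
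real form $V^\theta$, on which the invariant bilinear form is positive
definite. This is the setting of \cite{M1, S}.

\begin{thm}\label{thm:ising}
Let $U$ be the subalgebra generated by $n \ge 1$ Ising vectors in a unitary
vertex operator algebra.

$(1)$ $U$ is strongly rational, and every irreducible $U$-module other than $U$
has lowest weight at least $1/16$.

$(2)$ $\dim U_k \le (3n)^{16k}$ for all $k \ge 0$.

$(3)$ $U$ has at most $4(3n)^{4c_U/3}$ irreducible modules.
\end{thm}

\prf The algebra $L(1/2,0)$ is strongly rational. Its irreducible modules have
lowest weights $0$, $1/2$, $1/16$ and quantum dimensions $1$, $1$, $\sqrt{2}$.
So (1) follows from Theorem \ref{thm:join} and Corollary \ref{cor:bounds} (1).
The free fermion realization gives
\begin{equation*}
\Theta_{L(1/2,0)}(q)=\prod_{m \ge 1}(1+q^{m-1/2})
+\sqrt{2}\,q^{1/16}\prod_{m \ge 1}(1+q^m).
\end{equation*}
Set $x=1/(3n)$ and $q=x^{16}$. Both products are at most $1+2x^8$. Hence
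\begin{equation*}
\Theta_{L(1/2,0)}(q)-1 \le 2x^8+\sqrt{2}\,x(1+2x^8)<\frac{3x}{2}=\frac{1}{2n}.
\end{equation*}
Corollary \ref{cor:bounds} (2) now gives (2). It also gives (3), since
$d_M \ge 1$ for every $M$. \quad\qed

\bigskip
An Ising vector $e$ defines an automorphism $\tau_e$ of $V$, its Miyamoto
involution \cite{M1}. It acts as $-1$ on the $L(1/2,1/16)$-isotypic component
of $V$ and as $1$ on the other two components. Thus it commutes with $\theta$
and preserves every vertex subalgebra containing $e$.

\begin{thm}\label{thm:group}
Let $V$ be a unitary vertex operator algebra with $V_1=0$, and let $U$ be the
subalgebra generated by Ising vectors $e^1,\ldots,e^n$.

$(1)$ $U$ contains at most $(3n)^{224}$ Ising vectors.

$(2)$ The automorphisms of $U$ commuting with $\theta$ form a group of order at
most $(3n)^{224n}$.

$(3)$ The order of the group $G$ of automorphisms of $V$ generated by
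$\tau_{e^1},\ldots,\tau_{e^n}$ is bounded by a function of $n$ alone.
\end{thm}

\prf For an Ising vector $e$ we have $(e,e)=1/4$. By Sakuma \cite{S}, the inner
product of two distinct Ising vectors lies in the set
\begin{equation*}
\Lambda=\Big\{0,\ \frac{1}{2^8},\ \frac{5}{2^{10}},\ \frac{3}{2^9},\
\frac{1}{2^7},\ \frac{13}{2^{10}},\ \frac{1}{2^5}\Big\}.
\end{equation*}
We use the standard argument for spherical codes \cite{DGS}. The real vector
space $U_2 \cap V^\theta$ has dimension $d \le (3n)^{32}$. For an Ising vector
$e \in U$, the function
\begin{equation*}
p_e(v)=\prod_{s \in \Lambda}(e-4s\,\om^U,v)
\end{equation*}
is a homogeneous polynomial of degree $7$ on this space. Since
$(\om^U,f)=1/4$ for any Ising vector $f \in U$, we have $p_e(f) \ne 0$ if and
only if $f=e$. So the $p_e$ are linearly independent, and their number is at
most $d^7$. This proves (1).

An automorphism as in (2) permutes the Ising vectors of $U$ and is determined
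by the images of $e^1,\ldots,e^n$. Hence (2) follows from (1).

If $g \in G$ is the identity on $U$, then
$g\tau_{e^i}g^{-1}=\tau_{ge^i}=\tau_{e^i}$ for all $i$. So the center of $G$
has index at most $(3n)^{224n}$ by (2). By Schur's theorem, the order of the
commutator subgroup $G'$ is bounded in terms of this index. Finally,
$|G/G'| \le 2^n$. \quad\qed

\bigskip
The exponents above are surely not optimal, but the types of growth are
correct. For $n \ge 2$, the Ising vectors in $V_{\sqrt{2}A_n}$ attached to the
$n$ simple roots generate those attached to all $n(n+1)/2$ positive roots. The
latter are linearly independent, and they are permuted faithfully by the
symmetric group of degree $n+1$ \cite{DLMN}. The case $n=2$ is the algebra $M$
of \cite{DLTYY}.

The polynomial bound on $\dim U_2$ does not follow merely from the fusion rules
for Ising vectors and the positivity of the form on the Griess algebra. The
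Matsuo algebra of the $3$-transposition group $3^m{:}2$ with parameter $1/32$
has both properties, and it is generated by $m+1$ axes. Its dimension is $3^m$.
By Theorem \ref{thm:ising}, for large $m$ it cannot be realized by Ising
vectors in a unitary vertex operator algebra.

\begin{rmk}\label{rmk:c}
We do not know whether $c_U$ is bounded in terms of $n$ in Theorem
\ref{thm:group}. It is so when $\om^U=\sum a_f f$ is a linear combination of
Ising vectors $f \in U$ with $a_f \ge 0$. Indeed, $((e^i)_1f,f)=2(e^i,f)$.
Hence by Lemma \ref{lem:vac} no $f$ is orthogonal to all the $e^i$, and so
$(f,\sum_i e^i) \ge 2^{-8}$. Since $\sum a_f=2c_U$ and
$(\om^U,\sum_i e^i)=n/4$, we get $c_U \le 32n$.
\end{rmk}

\begin{rmk}
Theorem \ref{thm:join} and Corollary \ref{cor:bounds} apply equally to the
other unitary minimal models, to the $3$-state Potts model, and to the $W_3$
algebra $\W$. By the classification in \cite{DLTYY}, $\W$ is positive and the
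least nonzero weight in its irreducible modules is $2/45$. Thus $n$ unitary
copies of $\W$ always generate a strongly rational algebra $U$. Its irreducible
modules other than $U$ have lowest weights at least $2/45$, and
$\dim U_k \le (Kn)^{45k/2}$ for an absolute constant $K$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ABD}
T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness,
{\itshape Trans. Amer. Math. Soc.} {\bfseries 356} (2004), 3391--3402.

\bibitem{B}
G. Buhl, A spanning set for VOA modules, {\itshape J. Algebra} {\bfseries 254}
(2002), 125--151.

\bibitem{CM}
S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator
subalgebras, arXiv:1603.05645.

\bibitem{CKLW}
S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras
to conformal nets and back, {\itshape Mem. Amer. Math. Soc.} {\bfseries 254}
(2018), no. 1213.

\bibitem{DGS}
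P. Delsarte, J. M. Goethals and J. J. Seidel, Spherical codes and designs,
{\itshape Geom. Dedicata} {\bfseries 6} (1977), 363--388.

\bibitem{DJX1}
C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory,
{\itshape Trans. Amer. Math. Soc.} {\bfseries 365} (2013), 6441--6469.

\bibitem{DJX2}
C. Dong, X. Jiao and F. Xu, On the Haagerup vertex operator algebras,
arXiv:2611.04778.

\bibitem{DLTYY}
C. Dong, C. H. Lam, K. Tanabe, H. Yamada and K. Yokoyama, $\Z_3$ symmetry and
$W_3$ algebra in lattice vertex operator algebras, {\itshape Pacific J. Math.}
{\bfseries 215} (2004), 245--296.

\bibitem{DLMN}
C. Dong, H. Li, G. Mason and S. P. Norton, Associative subalgebras of the
Griess algebra and related topics, in: {\itshape The Monster and Lie Algebras},
Walter de Gruyter, Berlin, 1998, 27--42.

\bibitem{DL}
C. Dong and X. Lin, Unitary vertex operator algebras, {\itshape J. Algebra}
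{\bfseries 397} (2014), 252--277.

\bibitem{DLN}
C. Dong, X. Lin and S.-H. Ng, Congruence property in conformal field theory,
{\itshape Algebra Number Theory} {\bfseries 9} (2015), 2121--2166.

\bibitem{EP}
P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate
growth in braided categories, arXiv:2412.17681.

\bibitem{FHL}
I. B. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex
operator algebras and modules, {\itshape Mem. Amer. Math. Soc.}
{\bfseries 104} (1993), no. 494.

\bibitem{FZ}
I. B. Frenkel and Y. Zhu, Vertex operator algebras associated to
representations of affine and Virasoro algebras, {\itshape Duke Math. J.}
{\bfseries 66} (1992), 123--168.

\bibitem{GZ}
B. Gui and H. Zhang, How are pseudo-$q$-traces related to (co)ends?,
arXiv:2508.04532.

\bibitem{H1}
Y.-Z. Huang, Vertex operator algebras and the Verlinde conjecture,
{\itshape Commun. Contemp. Math.} {\bfseries 10} (2008), 103--154.

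\bibitem{H2}
Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic
tensor product theory, {\itshape J. Pure Appl. Algebra} {\bfseries 213} (2009),
458--475.

\bibitem{I}
A. A. Ivanov, {\itshape The Monster Group and Majorana Involutions}, Cambridge
University Press, Cambridge, 2009.

\bibitem{JLY}
C. Jiang, C. H. Lam and H. Yamauchi, Vertex operator algebras generated by
Ising vectors of $\sigma$-type, {\itshape Math. Z.} {\bfseries 293} (2019),
425--442.

\bibitem{KW}
V. G. Kac and M. Wakimoto, Modular and conformal invariance constraints in
representation theory of affine algebras, {\itshape Adv. Math.}
{\bfseries 70} (1988), 156--236.

\bibitem{LYY}
C. H. Lam, H. Yamada and H. Yamauchi, McKay's observation and vertex operator
algebras generated by two conformal vectors of central charge $1/2$,
{\itshape Int. Math. Res. Pap.} (2005), 117--181.

\bibitem{Li1}
H. Li, Symmetric invariant bilinear forms on vertex operator algebras,
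{\itshape J. Pure Appl. Algebra} {\bfseries 96} (1994), 279--297.

\bibitem{Li2}
H. Li, Abelianizing vertex algebras, {\itshape Comm. Math. Phys.}
{\bfseries 259} (2005), 391--411.

\bibitem{Ma}
A. Matsuo, $3$-transposition groups of symplectic type and vertex operator
algebras, {\itshape J. Math. Soc. Japan} {\bfseries 57} (2005), 639--649.

\bibitem{Mc}
R. McRae, On rationality for $C_2$-cofinite vertex operator algebras,
arXiv:2108.01898.

\bibitem{M1}
M. Miyamoto, Griess algebras and conformal vectors in vertex operator algebras,
{\itshape J. Algebra} {\bfseries 179} (1996), 523--548.

\bibitem{M2}
M. Miyamoto, Modular invariance of vertex operator algebras satisfying
$C_2$-cofiniteness, {\itshape Duke Math. J.} {\bfseries 122} (2004), 51--91.

\bibitem{O}
OpenAI, Strongly rational unitary vertex operator algebras and conformal nets,
preprint, 2026, github.com/openai/math.

\bibitem{R}
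A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.

\bibitem{S}
S. Sakuma, $6$-transposition property of $\tau$-involutions of vertex operator
algebras, {\itshape Int. Math. Res. Not.} (2007), Art. ID rnm030.

\bibitem{Z}
Y. Zhu, Modular invariance of characters of vertex operator algebras,
{\itshape J. Amer. Math. Soc.} {\bfseries 9} (1996), 237--302.

\end{thebibliography}
\end{document}
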